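\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\cube}{\{-1,+1\}}
\newcommand{\Exp}{\operatorname*{\mathbf{E}}}
\newcommand{\Prob}{\operatorname*{\mathbf{P}}}
\newcommand{\I}{\mathbf{I}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\poly}{\operatorname{poly}}

\begin{document}

\title{Reflected Polynomials and MAX-3-SAT in Time $O(1.903^n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The \emph{MAX-$k$-SAT problem} asks for an assignment to $n$ Boolean
variables that satisfies as many as possible of a given list of
clauses of width $k$. For $k=2$, Williams improved exponentially on
exhaustive search in 2004, using fast matrix multiplication. He asked
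whether the same can be done for $k=3$, and the impossibility of doing
so later became a hardness hypothesis in fine-grained complexity.

We answer the question in the affirmative. We give randomized
algorithms with running time
\begin{itemize}
\item $O(1.903^n)$ for MAX-3-SAT, and for optimizing any cubic
polynomial on the Boolean hypercube;
\item $O(1.619^n)$ for MAX-2-SAT and MAX-CUT, and for optimizing any
quadratic polynomial on the Boolean hypercube.
\end{itemize}
Both bounds hold for arbitrary rational weights, up to an additive term
polynomial in the input length. Neither algorithm multiplies matrices.
The proofs loosely parallel the two-stage scheme of Sherstov's \emph{algorithmic
polynomials}: we approximate the set of optimal solutions by a
low-weight combination of simpler functions, and then treat each of
those accurately enough to absorb the weight.
\end{abstract}

\maketitle

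\section{Introduction}

Let $f\colon\cube^n\to\mathbb{Q}$ be a polynomial of degree at most
$k$, given by its coefficients. This paper studies the time needed to
find a point at which $f$ is smallest. The problem includes every
weighted constraint satisfaction problem with Boolean variables and
arity $k$, because a function of $k$ variables is a polynomial of
degree at most $k$. Familiar examples are MAX-CUT and MAX-2-SAT for
$k=2$, and MAX-3-SAT and MAX-3-LIN for $k=3$. Exhaustive search takes
time $2^n$ up to a polynomial factor. The basic question is whether the
base $2$ can be lowered.

For the decision problem $k$-SAT, a smaller base has long been known
for every fixed $k$. Optimization has been much more resistant. The
principal result is due to Williams~\cite{W05}, who solved the case
$k=2$ with polynomially bounded weights in time $2^{\omega n/3+o(n)}$,
where $\omega$ is the exponent of matrix multiplication. His algorithm
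splits the variables into three blocks and looks for a triangle in a
graph on the partial assignments. It depends on the fact that no
constraint touches all three blocks. For $k=3$ the graph becomes a
hypergraph, for which no comparable speedup is known, and Williams
posed this case as an open problem.

We show that the hypergraph can be avoided. Adding to $f$ a copy of
itself with some variables negated cancels enough monomials to simplify
the problem. For a random set of negated variables, the sum retains
enough information to locate the minimum of $f$. This gives an
exponential improvement for $k=3$ and a new algorithm for $k=2$.

\subsection{MAX-3-SAT}

Previous algorithms for MAX-3-SAT fall into two groups. For formulas
with at most $cn$ clauses, Dantsin and Wolpert~\cite{DW06} obtained
running time $(2-\epsilon_c)^n$. In their work and its
refinements~\cite{CS15,ACW16}, the constant $\epsilon_c$ tends to zero
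as $c$ grows. For formulas of arbitrary density, the best bound known to
us is $2^{n-n/\poly(\log n)}$, due to Alman, Chan, and
Williams~\cite{ACW16}, for polynomially bounded weights. The conjecture
that no algorithm runs in time $O((2-\epsilon)^n)$ for a constant
$\epsilon>0$ is called the \emph{MAX-3-SAT hypothesis}. It has been used
as a basis for conditional lower bounds~\cite{LVW18,EFMR24}. We disprove
it for randomized algorithms. Throughout the paper,
\[
\varphi=\frac{1+\sqrt5}{2}=1.6180\ldots,\qquad
\psi=\sqrt{2+\varphi}=1.9021\ldots.
\]

\begin{thm}[Cubic polynomials]\label{thm:MAIN-cubic}
There is a randomized algorithm that takes a polynomial
$f\colon\cube^n\to\mathbb{Q}$ of degree at most $3$, described by $s$
bits, and finds a minimizer of $f$ with probability at least $1-2^{-n}$
in time
\[
\psi^n\,n^{O(\log n)}+\poly(s).
\]
In particular, weighted MAX-3-SAT is solvable in time
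$O(1.903^n)+\poly(s)$.
\end{thm}

\noindent The theorem places no restriction on the number of clauses or
on the weights. It does not contradict the hyperclique hypothesis
of~\cite{LVW18}, since the known reduction goes from MAX-3-SAT to
hyperclique detection and not the other way.

\subsection{MAX-2-SAT and MAX-CUT}

With the bound $\omega<2.3714$ of Alman et al.~\cite{ADVXXZ25},
Williams's algorithm runs in time $O(1.73^n)$. Its running time also
depends polynomially on the magnitude of the weights. For large weights,
his reduction leads instead to the minimum-weight triangle problem;
see~\cite{ABDN18} for a discussion of weighted MAX-CUT and its
connections. We obtain a smaller base, for all weights.

\begin{thm}[Quadratic polynomials]\label{thm:MAIN-quadratic}
There is a randomized algorithm that takes a polynomial
$f\colon\cube^n\to\mathbb{Q}$ of degree at most $2$, described by $s$
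bits, and finds a minimizer of $f$ with probability at least $1-2^{-n}$
in time
\[
\varphi^n\,n^{O(\log n)}+\poly(s).
\]
In particular, weighted MAX-2-SAT and weighted MAX-CUT are solvable in
time $O(1.619^n)+\poly(s)$.
\end{thm}

\noindent To match Theorem~\ref{thm:MAIN-quadratic}, even for unit
weights, Williams's algorithm would need $\omega<2.083$. Our algorithm
uses only sampling, sorting, and recursion.

\subsection{Listing near-optimal solutions}

Both theorems follow from a result on listing the points at which $f$ is
at most a given threshold $t$. For every $\lambda>0$, the number of such
points is at most $\sum_x2^{(t-f(x))/\lambda}$, which is the usual
Chernoff estimate. We list them in time close to this estimate, plus an
overhead.

\begin{thm}[Listing]\label{thm:MAIN-listing}
Let $f\colon\cube^n\to\ZZ$ be a polynomial of degree at most $3$ with
integer coefficients whose absolute values sum to at most $2^L$. Given
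$f$ and an integer $t\geq\min f$, one can list $\{x:f(x)\le t\}$ with
probability at least $1-2^{-n}$ in expected time
\[
(n+L)^{O(\log n)}\cdot\inf_{\lambda>0}
\Bigl\{\psi^n\,2^{(t-\min f)/\lambda}
+\sum_{x\in\cube^n}2^{(t-f(x))/\lambda}\Bigr\}.
\]
If $f$ has degree at most $2$, then $\psi$ can be replaced by $\varphi$.
\end{thm}

\noindent For $t=\min f$ and $\lambda\to0$, the expression in braces
tends to $\psi^n$ plus the number of minimizers.

\subsection{Our techniques}

Our proofs loosely parallel a plan that Sherstov~\cite{S18} used to construct
approximating polynomials for surjectivity and for symmetric functions.
He first approximates the target by a linear combination of
conjunctions, which in one of his proofs arises from a sampling
experiment. The \emph{weight} of the combination, meaning the sum of the
absolute values of its coefficients, is exponential but small. He then
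replaces each conjunction by its own approximant, with an error small
enough to survive multiplication by that weight. We use no theorem
from~\cite{S18}, but we borrow the idea of a low-weight combination. In our setting the
approximation is one-sided, its error is measured on average, and the
resource is running time rather than degree.

\subsubsection*{The reflection theorem}
For a set $D$ of coordinates, let $x^D$ be the point $x$ with the
coordinates in $D$ negated. Our sampling experiment picks $D$ at random
and tests whether $f(x)+f(x^D)$ is small. Suppose that a $p$ fraction of
the hypercube is nearly optimal. An optimal point $x$ passes the test
whenever $x^D$ is nearly optimal, which has probability $p$. A random
point passes only if both $x$ and $x^D$ are nearly optimal, which has
probability $p^2$. The expected outcome of the test, divided by $p$, is
thus an approximant for the set of optimal points with weight $1/p$ and
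average error $p$. The reflection theorem turns this observation into a
general reduction from listing for $f$ to listing for the functions
$f(x)+f(x^D)$.

\subsubsection*{Quadratic polynomials}
If $f$ is quadratic, then $f(x)+f(x^D)$ has no monomial that joins $D$
to its complement. The test is therefore a disjunction of conjunctions,
each made of one condition on the variables in $D$ and one on the rest.
We list the two sides recursively and merge the lists. The golden ratio
arises as the fixed point of the recursion.

\subsubsection*{Cubic polynomials}
If $f$ is cubic, then $f(x)+f(x^D)$ is quadratic in the variables in
$D$. We fix the other variables in all possible ways and apply the
quadratic algorithm. The outer weight is about $(2/\psi)^n$, and the
inner overhead per point is about $(\psi/2)^{2n}$, which absorbs it. The
listing guarantee is essential here. The point that we seek need not
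minimize the inner quadratic polynomial.

\subsubsection*{Related ideas}
The merging step is the meet-in-the-middle method of Horowitz and
Sahni~\cite{HS74}. Comparing the survival probability of a special point
with that of a typical one is the principle of dependent random
choice~\cite{FS11}, and it also underlies the representation technique
for subset sum~\cite{HJ10}. The dichotomy between many and few nearly
optimal solutions appears in the quantum algorithms of Dalzell et
al.~\cite{DPCB23}. To our knowledge, the reflection test has not been
used for these problems before.

\section{Preliminaries}

\subsection{Notation}

We write $[m]=\{1,2,\ldots,m\}$ and $a^+=\max\{a,0\}$, and we take
logarithms to base $2$. The symbol $\I[C]$ equals $1$ if the condition
$C$ holds and $0$ otherwise. Unless stated otherwise, random points
$x\in\cube^m$ and random sets $D\subseteq[m]$ are uniformly distributed.
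The restriction of $x$ to the coordinates in $D$ is denoted $x|_D$, and
$\overline D=[m]\setminus D$.

Polynomials on $\cube^m$ are multilinear and are written
$f(x)=\sum_Sf_S\prod_{i\in S}x_i$. We put $\|f\|=\sum_S|f_S|$. For a
function $f$ on $\cube^m$ and a real $\lambda>0$, define
\[
Z(f,\lambda)=\Exp_x\,2^{-f(x)/\lambda}.
\]
If $f\geq0$, then $Z(f,\lambda)$ is continuous and nondecreasing in
$\lambda$, and it tends to $1$ as $\lambda\to\infty$.

\subsection{Reflections}

For $D\subseteq[m]$, define the function $R_Df$ by
\[
(R_Df)(x)=f(x)+f(x^D).
\]

\begin{fact}\label{fact:cancel}
Let $f$ be a polynomial on $\cube^m$, and let $D\subseteq[m]$.
\begin{enumerate}
\item[(i)] If $\deg f\le2$, then
$(R_Df)(x)=g(x|_D)+h(x|_{\overline D})$ for some polynomials $g,h$ of
degree at most $2$.
\item[(ii)] If $\deg f\le3$, then every way of fixing the variables in
$\overline D$ turns $R_Df$ into a polynomial of degree at most $2$.
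\end{enumerate}
All of these polynomials have norm at most $2\|f\|$, and they have
integer coefficients if $f$ does.
\end{fact}

\begin{proof}
Negating the variables in $D$ multiplies $\prod_{i\in S}x_i$ by
$(-1)^{|S\cap D|}$. Hence
\[
(R_Df)(x)=2\sum_{S:\,|S\cap D|\text{ even}}f_S\prod_{i\in S}x_i.
\]
If $|S|\le3$ and $|S\cap D|$ is even, then $|S\cap D|\in\{0,2\}$. If
moreover $|S|\le2$, then $S\subseteq\overline D$ or $S\subseteq D$.
\end{proof}

Call $D\subseteq[m]$ \emph{balanced} if $m/10\le|D|\le9m/10$.

\begin{fact}\label{fact:random-D}
Let $D\subseteq[m]$ be random. Then:
\begin{enumerate}
\item[(i)] $x^D$ is uniformly distributed for each fixed $x$;
\item[(ii)] $\Exp_D\,a^{|D|}b^{m-|D|}=((a+b)/2)^m$ for all reals
$a,b>0$;
\item[(iii)] $D$ is balanced with probability at least $1-2^{1-m/2}$.
\end{enumerate}
\end{fact}

\begin{proof}
Part (i) holds because $D\mapsto x^D$ is a bijection, and (ii) is the
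binomial theorem. For (iii), the number of subsets of size at most
$m/10$ is at most $(10e)^{m/10}\le2^{m/2}$, and the same holds for
subsets of size at least $9m/10$.
\end{proof}

\subsection{Quantiles}

We will locate the nearly optimal values of a function by sampling.

\begin{fact}\label{fact:quantile}
Let $N\ge1$ and $j\ge0$ be integers, and let $f$ be a real function on
$\cube^m$. Let $\theta$ be the $6N$-th smallest of the values of $f$ at
$6N\cdot2^j$ independent random points. Then with probability at least
$1-2\cdot2^{-N}$,
\begin{equation}\label{eq:quantile}
\Prob_x[f(x)\le\theta]\ge2^{-j-1}\qquad\text{and}\qquad
\Prob_x[f(x)<\theta]\le2^{-j+1}.
\end{equation}
\end{fact}

\begin{proof}
The set $A=\{y:\Prob_x[f(x)\le f(y)]<2^{-j-1}\}$ has density less than
$2^{-j-1}$. If the first inequality fails, then at least $6N$ samples
fall in $A$, whereas at most $3N$ are expected. By the Chernoff bound,
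this has probability at most $e^{-N}$.

The second inequality is trivial for $j\le1$. For $j\geq2$, let $b$ be
the least value of $f$ with $\Prob_x[f(x)\le b]>2^{-j+1}$. If the
inequality fails, then $\theta>b$. In that case fewer than $6N$ samples
have value at most $b$, whereas more than $12N$ are expected. This too
has probability at most $e^{-N}$.
\end{proof}

\subsection{Weights and the computational model}

Large coefficients are handled by the following result.

\begin{thm}[Frank and Tardos~\cite{FT87}]\label{thm:FT}
Given $w\in\mathbb{Q}^d$ and a positive integer $M$, one can compute in
polynomial time a vector $w'\in\ZZ^d$ with
$\|w'\|_\infty\le2^{4d^3}M^{d(d+2)}$ such that $\langle w,b\rangle$ and
$\langle w',b\rangle$ have the same sign for every $b\in\ZZ^d$ with
$\|b\|_1\le M-1$.
\end{thm}

We work on a random access machine. Fix the number of variables $n$ of
the input polynomial and an integer $L\geq0$ such that its norm is at
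most $2^L$, and set
\[
N=10(n+L)+100.
\]
Apart from the initial use of Theorem~\ref{thm:FT}, every polynomial
handled by our algorithms has $m\le n$ variables, degree at most $3$,
integer coefficients, and norm at most $2^{L+n}$. We assume these
properties from now on. Evaluating such a polynomial, restricting it,
or applying $R_D$ takes time $N^{O(1)}$. Thresholds can be assumed to
have $O(N)$ bits, since for larger ones the answer is the empty set or
the whole hypercube. The notation $N^{O(1)}$ always hides an absolute
constant.

\subsection{Listers}

The next definition records the guarantee that is passed from one level
of the recursion to the next.

\begin{defn}\label{def:lister}
Let $\Omega,K\ge1$. An \emph{$(\Omega,K)$-lister} for
$f\colon\cube^m\to\ZZ$ is a randomized algorithm that takes an integer
$t$ and outputs a subset of $\{x:f(x)\le t\}$, with the following
properties.
\begin{enumerate}
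\item[(i)] The output is all of $\{x:f(x)\le t\}$ with probability at
least $1-2^{-N}$.
\item[(ii)] For every real $\lambda>0$, the expected running time is at
most
\begin{equation}\label{eq:lister}
K\Bigl(\Omega\cdot2^{(t-\min f)^+/\lambda}
+\sum_{x\in\cube^m}2^{(t-f(x))/\lambda}\Bigr).
\end{equation}
\end{enumerate}
\end{defn}

\noindent The algorithm is not told $\lambda$ or $\min f$. The
bound~\eqref{eq:lister} does not change when the same constant is added
to $f$ and $t$. For $a\geq1$, an $(a\Omega,K)$-lister is also an
$(\Omega,aK)$-lister. All our listers are constructed uniformly from
$f$, and their parameters are explicit.

Two routine devices will be used repeatedly. First, errors are
one-sided. It therefore suffices to achieve error $2^{-N/2}$ in~(i),
because the union of two independent runs then has error $2^{-N}$.
Second, any algorithm can be interleaved with exhaustive search. This
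at most doubles the running time, does not increase the error, and
limits the worst-case time to $2^mN^{O(1)}$. After interleaving, an event
of probability $N^{O(1)}2^{-N}$ contributes only $N^{O(1)}$ to the
expected running time.

\section{The reflection theorem}

This section reduces listing for a function $f$ to listing for the
functions $R_Df$. The argument makes no use of the degree of $f$.

\begin{thm}[Reflection theorem]\label{thm:reflection}
Let $f\colon\cube^m\to\ZZ$ be given, and let $J$ be an integer with
$3\le J\le m/2-3$. Suppose that $R_Df$ has an $(\Omega_D,K)$-lister for
every balanced $D\subseteq[m]$. Let $\Omega\geq1$ be a real with
\[
\Omega\ge2^{-m}\sum_{D\text{ balanced}}\Omega_D.
\]
Then $f$ has a $(2^J\Omega+2^{m-J},\;KN^{O(1)})$-lister.
\end{thm}

\noindent For the best choice of $J$, the new overhead is roughly the
geometric mean of $\Omega$ and $2^m$. Any exponential savings for the
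functions $R_Df$ thus yields exponential savings for $f$.

\subsection{Proof strategy}

The following informal calculation shows where the savings come from.
Let $f$ be quadratic, with a unique minimizer $x^*$ and $f(x^*)=0$.
Suppose that a $p$ fraction of the points have $f(x)\le\theta$. Pick $D$
at random and list the points with
\begin{equation}\label{eq:test}
f(x)+f(x^D)\le\theta.
\end{equation}
The list contains $x^*$ with probability $p$. Since $f\ge0$,
inequality~\eqref{eq:test} forces both of its terms to be at most
$\theta$, so the list has expected length at most $p^22^m$. When $D$
contains half of the coordinates, Fact~\ref{fact:cancel}(i) lets us
produce the list by sorting two tables of size $2^{m/2}$. The total cost
of $1/p$ trials is about $2^{m/2}/p+p2^m$, which is $2^{3m/4}$ for
$p=2^{-m/4}$.

For the recursion we must also find points that are not optimal. To
catch a point with $f(x)\le t$, we have to relax the right-hand side
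of~\eqref{eq:test} to $t+\theta$, and the count $p^22^m$ is then no
longer valid. We replace counting by the exponential moment
$Z(f,\lambda)$, which is exactly squared by a random reflection. We then
show that some sampled threshold $\theta$ loses only a polynomial factor
against this moment.

\subsection{The outer approximant}

\begin{lem}\label{lem:outer}
Let $f\colon\cube^m\to\ZZ$, let $t,\theta$ be integers, and let
$p=\Prob_x[f(x)\le\theta]$. Then for every $x$ with $f(x)\le t$,
\begin{equation}\label{eq:outer-hit}
\Prob_D[D\text{ is balanced and }(R_Df)(x)\le t+\theta]
\;\ge\;p-2^{1-m/2}.
\end{equation}
Moreover, for every $\lambda>0$,
\begin{equation}\label{eq:outer-moment}
\Exp_D\sum_x2^{-(R_Df)(x)/\lambda}=2^m\,Z(f,\lambda)^2.
\end{equation}
\end{lem}

\begin{proof}
If $f(x)\le t$ and $f(x^D)\le\theta$, then $(R_Df)(x)\le t+\theta$. So
\eqref{eq:outer-hit} follows from Fact~\ref{fact:random-D}(i) and~(iii).
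Next,
\begin{align*}
\Exp_D\sum_x2^{-(R_Df)(x)/\lambda}
&=\sum_x2^{-f(x)/\lambda}\,\Exp_D2^{-f(x^D)/\lambda}\\
&=\sum_x2^{-f(x)/\lambda}\,Z(f,\lambda)\\
&=2^m\,Z(f,\lambda)^2,
\end{align*}
where the second step uses Fact~\ref{fact:random-D}(i).
\end{proof}

In the language of approximation, the same calculation shows that for
$p>0$ the function
\[
x\mapsto\frac1p\,\Exp_D\,\I[(R_Df)(x)\le t+\theta]
\]
is a pointwise upper bound on $\I[f(x)\le t]$, with weight $1/p$ and
mean at most $2^{(t+\theta)/\lambda}Z(f,\lambda)^2/p$. Our algorithm
samples the terms of this combination.

\subsection{Choosing the threshold}

\begin{lem}\label{lem:threshold}
Let $f\geq0$ be a function on $\cube^m$. Let
$\theta_0,\theta_1,\ldots,\theta_J$ be reals such that
$\Prob_x[f(x)<\theta_j]\le2^{-j+1}$ for each $j$. If $\lambda>0$
satisfies $Z(f,\lambda)\ge2^{2-J}$, then for some
$j\in\{0,1,\ldots,J\}$,
\[
2^{j+\theta_j/\lambda}\le\frac{8(J+1)}{Z(f,\lambda)}.
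\]
\end{lem}

\begin{proof}
For $j=0,1,\ldots,J$, let $A_j$ be the set of points $x$ for which $j$
is the least index with $f(x)\ge\theta_j$. Let $B$ be the set of
remaining points. For $j\ge1$, every point of $A_j$ has
$f(x)<\theta_{j-1}$. Hence $A_j$ has density at most $2^{2-j}$, a bound
that is trivially true for $j=0$ as well. Every point of $B$ has
$f(x)<\theta_J$, so $B$ has density at most $2^{1-J}$. Therefore
\begin{align*}
Z(f,\lambda)&\le2^{1-J}+\sum_{j=0}^J2^{2-j}\,2^{-\theta_j/\lambda}\\
&\le\frac{Z(f,\lambda)}2+4(J+1)\max_j2^{-j-\theta_j/\lambda},
\end{align*}
where the first step uses $f\ge0$ on $B$ and $f\ge\theta_j$ on $A_j$,
and the second uses the hypothesis on $Z(f,\lambda)$. Rearranging
completes the proof.
\end{proof}

\subsection{Proof of the reflection theorem}

\begin{proof}[Proof of Theorem~\ref{thm:reflection}]
We describe the algorithm, bound its error, and then bound its running
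time.

\medskip
\textsc{Step 1: The algorithm.} On input $t$, we start one thread for
each $j=0,1,\ldots,J$. Thread $j$ does the following.
\begin{enumerate}
\item[(a)] Compute a threshold $\theta_j$ as in
Fact~\ref{fact:quantile}.
\item[(b)] Draw $4N\cdot2^j$ independent random sets $D\subseteq[m]$.
For each one that is balanced, run the lister for $R_Df$ on input
$t+\theta_j$.
\item[(c)] Output all points found in~(b) that satisfy $f(x)\le t$.
\end{enumerate}
We interleave the threads with each other and with exhaustive search,
and return the output of whichever finishes first. For the analysis,
imagine that every thread is run to completion. Let $G$ be the event
that $\theta_j$ satisfies~\eqref{eq:quantile} for all $j$. By
Fact~\ref{fact:quantile}, the event $G$ fails with probability at most
$2(J+1)2^{-N}$.

\medskip
\textsc{Step 2: Error analysis.} Fix thresholds for which $G$ holds, an
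index $j$, and a point $x$ with $f(x)\le t$. By~\eqref{eq:outer-hit},
each set $D$ drawn in thread $j$ is balanced and satisfies
$(R_Df)(x)\le t+\theta_j$ with probability at least
\[
2^{-j-1}-2^{1-m/2}\ge2^{-j-2},
\]
where the inequality uses $j\le m/2-3$. The probability that no such set
is drawn is at most $e^{-N}$. If one is drawn, then the call for the
first such set misses $x$ with probability at most $2^{-N}$. By a union
bound over $j$ and $x$, all threads give the correct output except with
probability
\[
2(J+1)2^{-N}+(J+1)\cdot2^m\cdot2\cdot2^{-N}\le2^{-N/2}.
\]
As noted after Definition~\ref{def:lister}, this suffices.

\medskip
\textsc{Step 3: Running time.} The failure of $G$ contributes $N^{O(1)}$
to the expected running time, so we fix thresholds for which $G$ holds.
Subtract $\min f$ from $f$, from $t$, and from every $\theta_j$. This
subtracts $2\min f$ from both $R_Df$ and $t+\theta_j$, and so it changes
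none of the bounds~\eqref{eq:lister} that we use or wish to prove. We
may thus assume that $\min f=0$. It follows that $\theta_j\ge0$ and
$R_Df\ge0$.

Let $\lambda>0$ be arbitrary. If $Z(f,\lambda)\ge2^{2-J}$, put
$\lambda'=\lambda$. Otherwise, choose $\lambda'>\lambda$ with
$Z(f,\lambda')=2^{2-J}$, which is possible by continuity because
$2^{2-J}<1$. Abbreviate $Z'=Z(f,\lambda')$. Lemma~\ref{lem:threshold}
provides an index $j$ with
\begin{equation}\label{eq:good-j}
2^{j+\theta_j/\lambda'}\le\frac{8(J+1)}{Z'}.
\end{equation}
The sets $D$ are independent of the thresholds. The expected time that
thread $j$ spends inside the lister, per set $D$ drawn, is therefore at
most
\begin{align*}
&2^{-m}\sum_{D\text{ balanced}}K\Bigl(\Omega_D\,
2^{(t^++\theta_j)/\lambda'}
+2^{(t+\theta_j)/\lambda'}\sum_x2^{-(R_Df)(x)/\lambda'}\Bigr)\\
&\qquad\le K\,2^{\theta_j/\lambda'}
\bigl(\Omega\,2^{t^+/\lambda'}+2^{t/\lambda'}\,2^m(Z')^2\bigr),
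\end{align*}
where the first line applies~\eqref{eq:lister} with parameter $\lambda'$
together with $\min R_Df\ge0$ and $\theta_j\geq0$, and the second line
uses~\eqref{eq:outer-moment}. The other work of the thread takes time
$N^{O(1)}$ per sample and per point found. Interleaving costs a factor
of $J+2$. Multiplying by the number of sets drawn and
using~\eqref{eq:good-j}, we find that the whole algorithm takes expected
time at most
\begin{equation}\label{eq:total}
KN^{O(1)}\Bigl(\frac{\Omega}{Z'}\,2^{t^+/\lambda'}
+2^{t/\lambda'}\,2^mZ'\Bigr).
\end{equation}

Since $Z'\ge2^{2-J}$ and $\lambda'\ge\lambda$, the first term in
parentheses is at most $2^J\Omega\,2^{t^+/\lambda}$. If
$\lambda'=\lambda$, the second term equals $\sum_x2^{(t-f(x))/\lambda}$.
If $\lambda'>\lambda$, then $Z'=2^{2-J}$, and the second term is at most
$4\cdot2^{m-J}\,2^{t^+/\lambda}$. In both cases, \eqref{eq:total} is at
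most
\[
KN^{O(1)}\Bigl((2^J\Omega+2^{m-J})\,2^{t^+/\lambda}
+\sum_x2^{(t-f(x))/\lambda}\Bigr).\qedhere
\]
\end{proof}

\section{Quadratic polynomials}

Our goal in this section is the following theorem.

\begin{thm}\label{thm:quadratic}
Every polynomial of degree at most $2$ on $\cube^m$ has a
$(\varphi^m,\;N^{O(1+\log m)})$-lister.
\end{thm}

\noindent By Fact~\ref{fact:cancel}(i), we need a lister for a sum of two
polynomials on disjoint sets of variables. To divide the threshold
between the two summands we must know their minima, so we begin there.

\subsection{From listing to minimization}

\begin{lem}\label{lem:minimize}
Suppose that $f\colon\cube^m\to\ZZ$ has an $(\Omega,K)$-lister, where
$\Omega\ge2^{m/2}$. Then a minimizer of $f$ can be found with
probability at least $1-2^{-N}$ in worst-case time $K\Omega N^{O(1)}$.
\end{lem}

\begin{proof}
We run two procedures and return the best point that either of them
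finds. The first evaluates $f$ at $\lceil N2^m/\Omega\rceil\le N\Omega+1$
random points. If $f$ has at least $\Omega$ minimizers, it finds one
with probability at least $1-e^{-N}$.

The second procedure handles the case of fewer than $\Omega$ minimizers.
In that case, letting $\lambda\to0$ in~\eqref{eq:lister} shows that the
lister has expected running time at most $2K\Omega$ for every
$t\le\min f$. To \emph{test} an integer $t$, run the lister $N$ times on
input $t$, stopping each run after $\lceil4K\Omega\rceil$ steps. Declare
$t$ to be \emph{low} if some run finishes with empty output.

If $t\le\min f$, then by Markov's inequality some run finishes, except
with probability $2^{-N}$. For any $t$, the probability that some run
finishes with an incomplete list is at most $N2^{-N}$. Thus, except with
probability $(N+1)2^{-N}$, the test declares $t$ low if and only if
$t<\min f$, and for $t=\min f$ it produces a minimizer. Binary search in
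$[-2^N,2^N]$ now finds $\min f$ and a minimizer using at most $N+4$
tests.

In either case the error is at most $(N+4)(N+1)2^{-N}\le2^{-N/2}$.
Taking the better of two independent runs reduces it to $2^{-N}$.
\end{proof}

\subsection{Sums on disjoint variables}

\begin{lem}\label{lem:sum}
Let $g\colon\cube^{m_1}\to\ZZ$ and $h\colon\cube^{m_2}\to\ZZ$ have an
$(\Omega_1,K)$-lister and an $(\Omega_2,K)$-lister, respectively, where
$\Omega_i\ge2^{m_i/2}$. Then $f(y,z)=g(y)+h(z)$ has an
$(\Omega_1+\Omega_2,\;KN^{O(1)})$-lister.
\end{lem}

\begin{proof}
On input $t$, compute $\min g$ and $\min h$ by Lemma~\ref{lem:minimize}.
If $t<\min g+\min h$, output the empty set. Otherwise, use the two
listers to compute
\[
A=\{y:g(y)\le t-\min h\},\qquad B=\{z:h(z)\le t-\min g\}.
\]
Sort $B$ by the value of $h$. For each $y\in A$, scan $B$ in this order
and output $(y,z)$ for as long as $g(y)+h(z)\le t$. Every pair with
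$f(y,z)\le t$ belongs to $A\times B$, so the error is at most
$4\cdot2^{-N}\le2^{-N/2}$.

We interleave this algorithm with exhaustive search. To bound the
expected time, we may then assume that both minima are computed
correctly. Computing them takes time $K(\Omega_1+\Omega_2)N^{O(1)}$,
which settles the case $t<\min f$. Now let $t\ge\min f$ and $\lambda>0$.
The expected time to compute $A$ is at most
\begin{align*}
&K\Bigl(\Omega_1\,2^{(t-\min h-\min g)/\lambda}
+\sum_y2^{(t-\min h-g(y))/\lambda}\Bigr)\\
&\qquad\le K\Bigl(\Omega_1\,2^{(t-\min f)/\lambda}
+\sum_{y,z}2^{(t-f(y,z))/\lambda}\Bigr),
\end{align*}
where the inequality holds because the first sum is the part of the
second in which $z$ is a fixed minimizer of $h$. The bound for $B$ is
symmetric. The sizes of $A$ and $B$ are at most the times taken to
compute them. Sorting and scanning take time $N^{O(1)}$ per element of
$A$, per element of $B$, and per pair output. Finally, the number of
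pairs output is at most $\sum_{y,z}2^{(t-f(y,z))/\lambda}$.
\end{proof}

\subsection{Solving the recurrence}

\begin{proof}[Proof of Theorem~\ref{thm:quadratic}]
We construct by induction on $m$ a $(\varphi^m,K_m)$-lister for
quadratic polynomials in $m$ variables, with $K_m$ nondecreasing in $m$.
For $m<60$, exhaustive search gives $K_m=N^{O(1)}$.

Let $m\ge60$, and let $D$ be balanced. By Fact~\ref{fact:cancel}(i), the
function $R_Df$ is a sum of two quadratic polynomials on disjoint sets
of $|D|$ and $m-|D|$ variables. Both numbers are at most $0.9m$. Since
$\varphi>\sqrt2$, the inductive hypothesis and Lemma~\ref{lem:sum} give
an $(\Omega_D,\;K_{\lfloor0.9m\rfloor}N^{O(1)})$-lister for $R_Df$, where
\[
\Omega_D=\varphi^{|D|}+\varphi^{m-|D|}.
\]
Moreover,
\[
2^{-m}\sum_{D\text{ balanced}}\Omega_D
\le2\Bigl(\frac{1+\varphi}2\Bigr)^m
=2\Bigl(\frac{\varphi^2}2\Bigr)^m,
\]
where the first step uses Fact~\ref{fact:random-D}(ii) and the second
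uses $1+\varphi=\varphi^2$. Call the right-hand side $\Omega$, and note
that $\Omega\ge1$.

Choose an integer $J$ with $(2/\varphi)^m\le2^J\le4(2/\varphi)^m$. Then
$0.305m\le J\le0.306m+2$, and so $3\le J\le m/2-3$. We have
\[
2^J\Omega+2^{m-J}\le8\varphi^m+\varphi^m=9\varphi^m.
\]
The reflection theorem therefore yields a $(\varphi^m,K_m)$-lister for
$f$ with
\[
K_m=K_{\lfloor0.9m\rfloor}\,N^{O(1)}.
\]
This recurrence has depth $O(1+\log m)$, whence $K_m=N^{O(1+\log m)}$.

It remains to check our standing assumption on norms. By
Fact~\ref{fact:cancel}, each reflection at most doubles the norm. Along
any branch of the recursion there are fewer than $n$ reflections,
counting also the one made in the next section. So all norms are at most
$2^{L+n}$.
\end{proof}

\section{Cubic polynomials}

We now apply the reflection theorem once more, with
Theorem~\ref{thm:quadratic} as the inner algorithm.

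\subsection{Listing}

\begin{thm}\label{thm:cubic}
Every polynomial of degree at most $3$ on $\cube^n$ has a
$(\psi^n,\;N^{O(1+\log n)})$-lister.
\end{thm}

\begin{proof}
For $n<60$ we use exhaustive search, so assume that $n\ge60$. Fix a
balanced set $D$, and write $F=R_Df$. For each assignment $c$ to the
variables in $\overline D$, let $F_c$ be the corresponding restriction
of $F$. By Fact~\ref{fact:cancel}(ii) and Theorem~\ref{thm:quadratic},
each $F_c$ has a $(\varphi^{|D|},K)$-lister, where $K=N^{O(1+\log n)}$.

To list $\{x:F(x)\le t\}$, run all of these listers on input $t$. The
error is at most $2^n\cdot2^{-N}\le2^{-N/2}$. For every $\lambda>0$, the
expected total time of the calls is at most
\begin{align*}
&\sum_cK\Bigl(\varphi^{|D|}\,2^{(t-\min F_c)^+/\lambda}
+\sum_u2^{(t-F_c(u))/\lambda}\Bigr)\\
&\qquad\le K\Bigl(2^{n-|D|}\varphi^{|D|}\,2^{(t-\min F)^+/\lambda}
+\sum_x2^{(t-F(x))/\lambda}\Bigr),
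\end{align*}
where the inequality uses $\min F_c\ge\min F$. Thus $R_Df$ has an
$(\Omega_D,\;KN^{O(1)})$-lister with $\Omega_D=2^{n-|D|}\varphi^{|D|}$.
By Fact~\ref{fact:random-D}(ii),
\[
2^{-n}\sum_{D\text{ balanced}}\Omega_D
\le\Bigl(\frac{2+\varphi}2\Bigr)^n=\Bigl(\frac{\psi^2}2\Bigr)^n.
\]
Call the right-hand side $\Omega$, and note that $\Omega\ge1$.

Choose an integer $J$ with $(2/\psi)^n\le2^J\le4(2/\psi)^n$. Then
$0.072n\le J\le0.073n+2$, and so $3\le J\le n/2-3$. We have
\[
2^J\Omega+2^{n-J}\le4\psi^n+\psi^n=5\psi^n,
\]
and the reflection theorem completes the proof.
\end{proof}

Theorems~\ref{thm:quadratic} and~\ref{thm:cubic} together prove
Theorem~\ref{thm:MAIN-listing}.

\subsection{Optimization with arbitrary weights}

\begin{thm*}[restatement of Theorems~\ref{thm:MAIN-cubic}
and~\ref{thm:MAIN-quadratic}]
Let $f\colon\cube^n\to\mathbb{Q}$ be a polynomial described by $s$ bits.
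A minimizer of $f$ can be found with probability at least $1-2^{-n}$, in
time $\psi^nn^{O(\log n)}+\poly(s)$ if $\deg f\le3$, and in time
$\varphi^nn^{O(\log n)}+\poly(s)$ if $\deg f\le2$.
\end{thm*}

\begin{proof}
Let $w\in\mathbb{Q}^d$ be the vector of nonzero coefficients of $f$, so
that $d\le(n+1)^3$. For any points $x$ and $x'$, we have
$f(x)-f(x')=\langle w,b\rangle$ for a vector $b\in\{0,\pm2\}^d$ that
depends only on $x$, $x'$, and the monomials. Apply Theorem~\ref{thm:FT}
with $M=2d+1$. In time $\poly(s)$ we obtain a polynomial $f'$ with
integer coefficients that uses only monomials of $f$, has the same
minimizers as $f$, and has norm $2^{\poly(n)}$. For $f'$ we may take
$N=\poly(n)$. Now apply Lemma~\ref{lem:minimize} to the lister of
Theorem~\ref{thm:cubic} or Theorem~\ref{thm:quadratic}.

A clause of width at most $k$ is falsified exactly when a product of at
most $k$ factors of the form $(1\pm x_i)/2$ equals $1$, and otherwise
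that product is $0$. So the total weight of the falsified clauses is a
polynomial of degree at most $k$. Likewise, the weight of the edges left
uncut by $x$ is $\sum_{i<j}w_{ij}(1+x_ix_j)/2$. This proves the claims
about MAX-3-SAT, MAX-2-SAT, and MAX-CUT.
\end{proof}

\subsection{Generalizations}

The freedom to use large weights allows global constraints at no cost.

\begin{cor}
The running times in Theorems~\ref{thm:MAIN-cubic}
and~\ref{thm:MAIN-quadratic} remain valid for minimization subject to a
system of linear equations with integer coefficients, where $s$ now
counts the equations as well. In particular, weighted minimum bisection,
maximum bisection, and densest $k$-subgraph on $n$ vertices are solvable
in time $O(1.619^n)+\poly(s)$.
\end{cor}

\begin{proof}
For equations $\langle a_i,x\rangle=b_i$, minimize
\[
f(x)+(2\|f\|+1)\sum_i(\langle a_i,x\rangle-b_i)^2.
\]
The added term is quadratic, and $|f|\le\|f\|$ on the hypercube. Hence
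every feasible point has a smaller value than every infeasible one. The
three graph problems have a quadratic objective and one equation, which
fixes $\sum_ix_i$.
\end{proof}

Larger domains reduce to the Boolean case in the standard way.

\begin{cor}
For every fixed $q\ge2$, an optimal solution to a weighted constraint
satisfaction problem of arity $3$ with $n$ variables over a domain of
size $q$ can be found with probability at least $2/3$ in time
$(0.952q)^n\poly(s)$.
\end{cor}

\begin{proof}
Restrict each variable independently to a random pair of values. A fixed
optimal solution survives with probability $(2/q)^n$, and the restricted
objective is a cubic polynomial on $\cube^n$. Apply
Theorem~\ref{thm:MAIN-cubic} to $O((q/2)^n)$ independent restrictions,
and note that $\psi/2<0.952$.
\end{proof}

Our argument stops at degree $3$. A monomial of degree $4$ with two
variables in $D$ and two outside it survives the reflection and links
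the two sides. We do not know whether MAX-4-SAT can be solved in time
$O((2-\epsilon)^n)$. Our algorithms also use randomness and exponential
space, and we leave open whether either is necessary.

\begin{thebibliography}{99}

\bibitem{ABDN18}
A.~Abboud, K.~Bringmann, H.~Dell, and J.~Nederlof,
\emph{More consequences of falsifying SETH and the orthogonal vectors
conjecture}, STOC 2018.

\bibitem{ACW16}
J.~Alman, T.~M.~Chan, and R.~Williams,
\emph{Polynomial representations of threshold functions and algorithmic
applications}, FOCS 2016.

\bibitem{ADVXXZ25}
J.~Alman, R.~Duan, V.~Vassilevska Williams, Y.~Xu, Z.~Xu, and R.~Zhou,
\emph{More asymmetry yields faster matrix multiplication}, SODA 2025.

\bibitem{CS15}
R.~Chen and R.~Santhanam,
\emph{Improved algorithms for sparse MAX-SAT and MAX-$k$-CSP}, SAT 2015.

\bibitem{DPCB23}
A.~M.~Dalzell, N.~Pancotti, E.~T.~Campbell, and F.~G.~S.~L.~Brand\~ao,
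\emph{Mind the gap: Achieving a super-Grover quantum speedup by jumping
to the end}, STOC 2023.

\bibitem{DW06}
E.~Dantsin and A.~Wolpert,
\emph{MAX-SAT for formulas with constant clause density can be solved
faster than in $O(2^n)$ time}, SAT 2006.

\bibitem{EFMR24}
B.~C.~Esmer, J.~Focke, D.~Marx, and P.~Rz\k{a}\.zewski,
\emph{Fundamental problems on bounded-treewidth graphs: The real source
of hardness}, ICALP 2024.

\bibitem{FS11}
J.~Fox and B.~Sudakov,
\emph{Dependent random choice}, Random Structures \& Algorithms 38
(2011), 68--99.

\bibitem{FT87}
A.~Frank and \'E.~Tardos,
\emph{An application of simultaneous diophantine approximation in
combinatorial optimization}, Combinatorica 7 (1987), 49--65.

\bibitem{HS74}
E.~Horowitz and S.~Sahni,
\emph{Computing partitions with applications to the knapsack problem},
J.~ACM 21 (1974), 277--292.

\bibitem{HJ10}
N.~Howgrave-Graham and A.~Joux,
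\emph{New generic algorithms for hard knapsacks}, EUROCRYPT 2010.

\bibitem{LVW18}
A.~Lincoln, V.~Vassilevska Williams, and R.~Williams,
\emph{Tight hardness for shortest cycles and paths in sparse graphs},
SODA 2018.

\bibitem{S18}
A.~A.~Sherstov,
\emph{Algorithmic polynomials}, STOC 2018; arXiv:1801.04607.

\bibitem{W05}
R.~Williams,
\emph{A new algorithm for optimal 2-constraint satisfaction and its
implications}, Theoret.\ Comput.\ Sci.\ 348 (2005), 357--365;
preliminary version in ICALP 2004.

\end{thebibliography}

\end{document}
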